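\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thrm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\HH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\U{{\mathcal U}}
\def\e{{\mathbf e}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Integral Hitchin representations and friezes]{Integral Hitchin representations and friezes on finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that integral points are dense in higher Teichm\"uller spaces once finite covers are allowed. More precisely, for $n\ge3$ every Hitchin representation of a closed surface group in $SL_n(\R)$ is approximated, on a finite cover, by a Zariski dense Hitchin representation in $SL_n(\Z)$ with almost the same lengths and flag curve. It follows that the entropies of thin Hitchin subgroups of $SL_n(\Z)$ are dense in the whole possible range, and that every positive real $SL_n$-frieze on an unpunctured bordered surface of negative Euler characteristic is almost proportional to an integral one on a finite cover. The proof combines a study of orbits in the space of lattices with a probabilistic gluing of surfaces.
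\end{abstract}

\maketitle
{\small
\setcounter{tocdepth}{1}
\tableofcontents
}

\section{Introduction}

Conway and Coxeter~\cite{CC} showed that frieze patterns of positive integers are indexed by triangulated polygons. Felikson and Tumarkin~\cite{FT} extended this to marked bordered surfaces, and their proof explains the answer geometrically. A frieze is an integral point of the decorated Teichm\"uller space, its holonomy lies in $SL_2(\Z)$, and so the Farey triangulation descends to the surface. Integral points are therefore scarce in rank one. A bordered surface carries finitely many friezes up to the mapping class group, and a compact surface without boundary has no hyperbolic structure with holonomy in $SL_2(\Z)$.

For $SL_n$ with $n\ge3$, the role of the Teichm\"uller space is played by the Hitchin component~\cite{H,La} and, for bordered surfaces, by the positive spaces of Fock and Goncharov~\cite{FG}. A Zariski dense integral point of the Hitchin component is a thin surface subgroup of $SL_n(\Z)$. Such points were constructed for $n=3$ in~\cite{LRT}, for $n=4$ in~\cite{LT1}, and for odd $n$ in~\cite{LT2}; see~\cite{A} for other non-cocompact lattices and~\cite{KK} for examples related to Markov-type equations. Already for $n=3$, one surface can carry infinitely many inequivalent integral points~\cite{LRT}, so there is no finite list as in rank one. These examples come from explicit families or from bending arithmetic Fuchsian groups, and they leave open the basic question:

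\medskip
{\em Which geometry can an integral point have?}
\medskip

We show that, up to an arbitrarily small error, there is no restriction at all. For $g\in SL_n(\R)$, let $\lambda_1(g)\ge\dots\ge\lambda_n(g)$ be the logarithms of the moduli of the eigenvalues, and put $\alpha_k=\lambda_k-\lambda_{k+1}$.

\begin{thrm}[Theorem~\ref{main}, Proposition~\ref{stable}]
Let $S$ be a closed oriented surface of genus at least two, let $n\ge3$, and let $\rho:\pi_1(S)\to SL_n(\R)$ be a Hitchin representation. For every $\varepsilon>0$ there are a finite cover $S'\to S$ and a Zariski dense Hitchin representation $\rho':\pi_1(S')\to SL_n(\Z)$ such that
\begin{equation}
\label{lengths}
e^{-\varepsilon}\le\frac{\alpha_k(\rho'(\gamma))}{\alpha_k(\rho(\gamma))}\le e^{\varepsilon}
\qquad\text{for all }1\ne\gamma\in\pi_1(S')\text{ and }0<k<n,
\end{equation}
and the flag curves of $\rho$ and $\rho'$ are uniformly $\varepsilon$-close.
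\end{thrm}

Covers cannot be avoided, since integral characters form a discrete set. On a fixed surface one has density of the rational points~\cite{AZ}.

The theorem has the following consequences. The {\em entropy} of $\rho$ is the exponential growth rate of the number of conjugacy classes with respect to the length $\frac12(\lambda_1-\lambda_n)\circ\rho$. It is at most $2/(n-1)$ by~\cite{PS}.

\begin{cor}
\label{entropy}
For every $n\ge3$, the entropies of Zariski dense Hitchin surface subgroups of $SL_n(\Z)$ are dense in $[0,\frac2{n-1}]$.
\end{cor}

\begin{cor}
\label{convex}
Every properly convex domain in $\R P^2$ that covers a closed projective surface of genus at least two is a limit of convex domains on which subgroups of $SL_3(\Z)$ act cocompactly.
\end{cor}

We also obtain a version for friezes (Theorem~\ref{friezes}): every positive real $SL_n$-frieze on an unpunctured bordered surface of negative Euler characteristic is almost proportional, on a finite cover, to a positive integral frieze with coefficients.

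\smallskip

The Main Theorem is an analogue, for a non-cocompact lattice of higher rank, of the Ehrenpreis conjecture proved by Kahn and Markovi\'c~\cite{KM2}. The surface subgroups of~\cite{KM1,KW,KLM} are modelled on Fuchsian groups, and the higher rank results of~\cite{KLM} concern cocompact lattices. The closest earlier statement is due to Bowen~\cite{Bo}. He approximated representations of {\em free} groups inside cocompact lattices, and convex cocompact free groups inside any lattice of $SO(n,1)$, and he raised the question for surface groups.

We borrow from~\cite{Bo} the notion of approximation, the use of Haar measure as a source of weights, and the convexity argument that discards all but finitely many excursions into the cusp. Two further ingredients are needed. The first is that, for almost every lattice, the excursions of its orbit under a Zariski dense Hitchin group are finite. This is where $n\ge3$ is used. The second deals with the surface relation. We cut the surface along a curve and perturb the representation at random, in such a way that the itinerary of the curve becomes exactly the same Markov chain when seen from either side. The two sides can then be glued without error. The perturbation is a version of the familiar splitting of a Markov kernel into a part independent of the starting point and a remainder.

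\smallskip

The paper is organized as follows. Section~\ref{prelim} collects the facts on Hitchin representations and reduces the Main Theorem to a local approximation statement. Finiteness of excursions is proved in Section~\ref{cusp}. In Section~\ref{states} we construct the random perturbation and a finite set of states, and in Section~\ref{gluing} we glue the cover. Section~\ref{bordered} treats friezes and describes the limits of the method.

\section{Hitchin representations and approximations}
\label{prelim}

Throughout the paper $n\ge3$, $G=SL_n(\R)$ and $\Gamma=SL_n(\Z)$. We fix a hyperbolic metric on $S$, so that $\pi=\pi_1(S)$ acts on $\HH^2$. We also fix a point $o\in\HH^2$ and a number $D$ such that every point of $\HH^2$ is within distance $D$ of the orbit $\pi o$. Norms on $\Lambda^k\R^n$ are Euclidean, and $\e=e_1\wedge\dots\wedge e_k$.

\subsection{Hitchin representations}

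A representation $\rho:\pi\to G$ is {\em Hitchin} if its projectivization can be deformed to a Fuchsian representation composed with an irreducible representation of $PSL_2(\R)$. This is an open condition, and it passes to subgroups of finite index. We use the following known facts.

\begin{itemize}
\item[(H1)] A Hitchin representation is Borel Anosov. It has a continuous equivariant {\em flag curve} $\xi=(\xi^1\subset\dots\subset\xi^{n-1})$ defined on $\partial\HH^2$, which depends continuously on $\rho$. For distinct points $\theta_i$, the sum $\sum\xi^{k_i}(\theta_i)$ is direct if $\sum k_i\le n$. See~\cite{La,GW}.

\item[(H2)] If $\gamma o\to\theta\in\partial\HH^2$ and $0<k<n$, then $\|\Lambda^k\rho(\gamma)\|\to\infty$, and every limit of $\Lambda^k\rho(\gamma)/\|\Lambda^k\rho(\gamma)\|$ has image $\Lambda^k\xi^k(\theta)$. See~\cite{BPS}.

\item[(H3)] Zariski dense representations are dense among Hitchin ones~\cite{LRW}. A Hitchin representation which is not Zariski dense preserves a non-degenerate bilinear form, so $\alpha_1=\alpha_{n-1}$ on its image (Guichard, see~\cite{Sa2}). This identity fails on every Zariski dense subgroup~\cite{Be}.

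\item[(H4)] If $\rho$ is Hitchin and Zariski dense, then there is $\nu\in(0,1)$ such that $\sum_{\gamma\in\pi}\|\Lambda^k\rho(\gamma)\|^{-\nu}<\infty$ for $0<k<n$.

\item[(H5)] A representation is Hitchin if and only if it has a continuous equivariant flag curve sending cyclically ordered quadruples to positive ones~\cite{FG}. Positive quadruples form a union of connected components of the space of pairwise transverse quadruples of flags~\cite{Lu}.
\end{itemize}

To see (H4), note that $\lambda_1+\dots+\lambda_k$ is a combination of the $\alpha_i$ with positive coefficients of sum $k(n-k)/2\ge1$. Since $\rho$ is not Fuchsian, the entropy of this length is less than $2/(k(n-k))$ by~\cite[Corollary~1.4]{PS}. That entropy is the critical exponent of the series~\cite{Sa1}.

\subsection{Diagonal form along a geodesic}

An {\em $r$-track} of a unit speed geodesic $\zeta$ is a sequence $\gamma_j\in\pi$ with $\dist(\gamma_jo,\zeta(jr))\le D$. Its {\em steps} $\gamma_{j-1}^{-1}\gamma_j$ belong to the finite set
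$$W_r=\{\beta\in\pi:\ |\dist(o,\beta o)-r|\le2D\}.$$
Call a diagonal matrix $t$ {\em steep} if $|t_{ii}|\ge2|t_{i+1,i+1}|$ for all $i$.

\begin{lemma}
\label{diagonal}
Let $\rho$ be Hitchin. There is a compact set $\Omega\subset G$ such that, for every large $r$, the following holds for all $\sigma$ in a neighbourhood of $\rho$ depending on $r$. For any $r$-track of any geodesic $\zeta$ there are $\kappa_j\in\Omega$ such that the matrices
$$t_j=\kappa_{j-1}^{-1}\,\sigma(\gamma_{j-1}^{-1}\gamma_j)\,\kappa_j$$
are diagonal and steep, and $\sigma(\gamma_j)\kappa_j$ takes the standard flag to $\xi_\sigma(\zeta(+\infty))$.
\end{lemma}

\begin{proof}
Put $\theta^\pm=\zeta(\pm\infty)$. Let $\kappa_j\in G$ have columns of equal length, the $i$-th one spanning $\xi_\sigma^i(\gamma_j^{-1}\theta^+)\cap\xi_\sigma^{n-i+1}(\gamma_j^{-1}\theta^-)$. The geodesics $\gamma_j^{-1}\zeta$ pass within distance $D$ of $o$, so by (H1) all $\kappa_j$ lie in one compact set. By equivariance $t_j$ is diagonal. For $\sigma=\rho$, the Anosov property says that the ratios of its consecutive entries grow exponentially in $r$, uniformly in $\zeta$. Once they exceed $3$, steepness for nearby $\sigma$ follows by continuity.
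\end{proof}

\subsection{Approximations}

The next definition follows~\cite{Bo}. Fix a finite generating set of $\pi$.

\begin{definition}
Let $V$ be a neighbourhood of $1$ in $G$. A {\em $V$-approximation} of $\rho$ consists of a finite index subgroup $\pi'\subset\pi$, a homomorphism $\rho':\pi'\to\Gamma$, and a map $\varphi:\pi\to G$ such that
$$\varphi(\gamma'\gamma)=\rho'(\gamma')\varphi(\gamma),\qquad \varphi(\gamma)^{-1}\varphi(\gamma\beta)\in\rho(\beta)V$$
for all $\gamma'\in\pi'$, all $\gamma\in\pi$ and all generators $\beta$. We call $\rho$ {\em approximable} if it has a $V$-approximation for every $V$.
\end{definition}

\begin{remark}
\label{formal}
Approximability does not depend on the generating set, and it is preserved under limits. It can be checked on a subgroup $\pi_0$ of finite index: given $\varphi$ on $\pi_0$, put $\varphi(\gamma h)=\varphi(\gamma)\rho(h)$ for $\gamma\in\pi_0$ and fixed coset representatives $h$.

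One may also require $\varphi(1)\in V$. Choose $q\in SL_n(\Q)$ close to $\varphi(1)^{-1}$, replace $\varphi,\rho'$ by $q\varphi,\,q\rho'q^{-1}$, and pass to the finite index subgroup on which $q\rho'q^{-1}$ is integral.
\end{remark}

\begin{prop}
\label{stable}
Let $\rho$ be Hitchin and $\varepsilon>0$. If $V$ is small enough, then for every $V$-approximation with $\varphi(1)\in V$ the representation $\rho'$ is Hitchin and satisfies~\eqref{lengths}, and its flag curve is uniformly $\varepsilon$-close to that of $\rho$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{diagonal} with $\sigma=\rho$ and a fixed $r$, and put
$$t'_j=\kappa_{j-1}^{-1}\varphi(\gamma_{j-1})^{-1}\varphi(\gamma_j)\kappa_j.$$
For small $V$ this is uniformly close to $t_j$. Let $Z_\eta\subset\Lambda^k\R^n$ be the cone of vectors $v$ whose distance to $\R\e$ is at most $\eta|\langle v,\e\rangle|$. A steep matrix maps $Z_\eta$ into $Z_{\eta/2}$. Given a small $\eta>0$, we can therefore choose $V$ so that $t'_j$ maps $Z_\eta$ into $Z_{3\eta/4}$ and multiplies $|\langle v,\e\rangle|$ there by a factor within $e^{\pm\eta}$ of $\|\Lambda^kt_j\|$.

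Strict invariance of the cone implies that the ratio of the first two singular values of $\Lambda^k(t'_1\cdots t'_m)$ grows exponentially in $m$, and that the nested cones $t'_1\cdots t'_mZ_\eta$ shrink to a line. Hence $\rho'$ is Borel Anosov~\cite{KLP,BPS}. Its flag curve $\xi'$ is continuous and transverse. Taking $\zeta(0)=o$ and $\gamma_0=1$, we see that $\Lambda^k\xi'^k(\zeta(+\infty))\subset\varphi(1)\kappa_0Z_\eta$. Thus $\xi'$ is uniformly close to $\xi$. In particular, it sends one cyclically ordered quadruple to a positive one. By connectedness it does so for all of them, and $\rho'$ is Hitchin by (H5).

Now let $\zeta$ be the axis of $\gamma\in\pi'$, and let $l$ be the translation length. Since $Z_\eta$ has non-empty interior, the logarithms of the norms of $\Lambda^k(t'_1\cdots t'_m)$ and $\Lambda^k(t_1\cdots t_m)$ differ by at most $\eta m+O(1)$. Applying this to the powers of $\gamma$, we find that the values of $\lambda_1+\dots+\lambda_k$ at $\rho'(\gamma)$ and $\rho(\gamma)$ differ by at most $\eta l/r$. So the values of $\alpha_k$ differ by at most $4\eta l/r$. Steepness gives $\alpha_k(\rho(\gamma))\ge(\log2)l/r$, and~\eqref{lengths} follows.
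\end{proof}

\section{Excursions into the cusp}
\label{cusp}

Let $X=\Gamma\backslash G$ be the space of unimodular lattices of row vectors, with its Haar probability measure and the right action of $G$. In this section $\rho$ is Hitchin and Zariski dense. Our main tool for handling the non-compactness of $X$ is the following.

\begin{prop}
\label{finite}
For every finite set $F\subset\pi$ there are a compact set $K\subset X$ and a neighbourhood $\U$ of $\rho$ with the following property. For every $\sigma\in\U$ and almost every $x\in X$, the graph with vertex set $\{\gamma\in\pi:\ x\sigma(\gamma)\notin K\}$, in which $\gamma$ is joined to $\gamma\beta$ for $\beta\in F$, has only finite components.
\end{prop}

We prepare the proof in Lemmas~\ref{height}--\ref{rays}. The first two adapt the height function method of~\cite{EMM,EM}. The insertion of independent unipotent elements in the third is in the spirit of~\cite{KKLM}.

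Let $d_k(x)$ be the least covolume of a rank $k$ sublattice of $x$, with $d_0=d_n=1$. Let $v_k=v_k(x)\in\Lambda^k\R^n$ be the exterior product of a basis of a sublattice attaining it. For a parameter $0<\tau<1$, put
$$f(x)=\max_{0\le k\le n}\frac{\tau^{k(n-k)}}{d_k(x)}.$$
This function is continuous and at least $1$, and it is proper by Mahler's criterion. Write $R(g)=\max_k\|\Lambda^kg^{-1}\|$, so that $f(xg)\le R(g)f(x)$.

\begin{lemma}
\label{height}
For all $x\in X$ and $g\in G$,
$$f(xg)\le\max\Bigl\{1,\ \ \tau R(g)f(x),\ \ f(x)\max_{0<k<n}\frac{\|v_k\|}{\|v_kg\|}\Bigr\}.$$
\end{lemma}

\begin{proof}
Let $v$ represent a primitive sublattice of $x$ of rank $0<k<n$. We have to bound $\tau^{k(n-k)}/\|vg\|$. If $v=\pm v_k$, the third term does this. Otherwise the intersection and the sum of the two sublattices have ranks $k-i$ and $k+i$ with $i\ge1$. Submodularity of covolume~\cite[Lemma~5.6]{EMM} gives $\|v\|^2\ge\|v\|\|v_k\|\ge d_{k-i}d_{k+i}$. The number $k(n-k)$ exceeds the mean of its values at $k\pm i$ by $i^2$. Hence $\tau^{k(n-k)}/\|v\|\le\tau f(x)$, and the second term gives the bound.
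\end{proof}

\begin{lemma}
\label{descent}
Every open arc $I\subset\partial\HH^2$ contains a finite set $\Theta$, whose points $\theta$ have neighbourhoods $O_\theta\subset\HH^2\cup\partial\HH^2$ with the following property. For every $x\in X$ there is $\theta\in\Theta$ such that
$$\|v_k(x)\rho(\beta)\|\ge4\|v_k(x)\|\qquad\text{whenever }0<k<n\text{ and }\beta o\in O_\theta.$$
\end{lemma}

\begin{proof}
Since $\Lambda^k\rho$ is irreducible, finitely many of the lines $\Lambda^k\xi^k(\theta)$ span $\Lambda^k\R^n$. Any finite subset of the circle can be moved by $\pi$ into any open arc. Therefore a non-zero row vector annihilates $\Lambda^k\xi^k(\theta)$ only for $\theta$ in a closed nowhere dense set.

Given unit row vectors $v_k\in\Lambda^k\R^n$ for $0<k<n$, we can thus find $\theta\in I$ such that no $v_k$ annihilates $\Lambda^k\xi^k(\theta)$. By compactness of the product of the unit spheres, $\theta$ can be taken in a finite set $\Theta$, with the pairings of the $v_k$ with unit vectors of these lines at least some fixed $c>0$ in absolute value. By (H2), $\|v_k\rho(\beta)\|\ge\frac c2\|\Lambda^k\rho(\beta)\|\ge4$ when $\beta o$ is close to $\theta$.
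\end{proof}

\begin{lemma}
\label{rays}
There is a compact set $K_1\subset X$ such that, for every $\sigma$ near $\rho$ and almost every $x$, each geodesic ray passes within distance $D$ of infinitely many points $\gamma o$ with $x\sigma(\gamma)\in K_1$.
\end{lemma}

\begin{proof}
Take $\nu<1$ from (H4) and put $\psi(g)=\sum_{0<k<n}\|\Lambda^kg\|^{-\nu}$. Let $N$ be the cube of lower unitriangular matrices with entries in $[0,1]$, with Lebesgue measure.

For a row vector $v\in\Lambda^k\R^n$, the polynomial $u\mapsto\langle vu,\e\rangle$ is affine in each entry of $u$. It vanishes identically only for $v=0$, so it has a coefficient of size comparable to $\|v\|$. Apply the inequality
$$\int_0^1|A+By|^{-\nu}dy\le C_\nu\max(|A|,|B|)^{-\nu}$$
to one variable at a time, always keeping the term that contains this coefficient. We get $\int_N|\langle vu,\e\rangle|^{-\nu}du\le C\|v\|^{-\nu}$. For steep $t$ we have $\|vut\|\ge\|\Lambda^kt\|\,|\langle vu,\e\rangle|$. Hence Lemma~\ref{height} gives
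$$\int_Nf(xut)^\nu du\le1+\Bigl(\tau^\nu\max_{u\in N}R(ut)^\nu+C\psi(t)\Bigr)f(x)^\nu.$$

If $t$ corresponds in Lemma~\ref{diagonal} to a step $\beta\in W_r$, then $\psi(t)\le C'\psi(\sigma(\beta))$, where $C'$ depends only on $\Omega$. By (H4), we can fix a large $r$ such that $CC'\sum_{\beta\in W_r}\psi(\sigma(\beta))<\frac14$ for $\sigma$ near $\rho$. Next take $\tau$ small and $T$ large. We obtain numbers $c(\beta)$ with $\sum_{\beta\in W_r}c(\beta)\le\frac12$ such that
\begin{equation}
\label{contract}
\int_Nf(xut)^\nu du\le c(\beta)f(x)^\nu\qquad\text{whenever }f(x)>T.
\end{equation}

Conjugation $u\mapsto tut^{-1}$ by a steep matrix at least halves the entries below the diagonal. So there is a compact set $N'\ni1$ containing all products
$$\bar u=\prod_{j=1}^m(t_1\cdots t_{j-1})\,u_j\,(t_1\cdots t_{j-1})^{-1}$$
with $u_j\in N$ and $t_j$ steep. Put $K_1=\{f\le T\}\,N'\,\Omega^{-1}$.

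Fix a compact set $Q\subset X$. Consider a word $\beta_1,\dots,\beta_m$ occurring as the first steps of some $r$-track with $\gamma_0=1$, and fix $\kappa_j,t_j$ for one such track. Suppose that
\begin{equation}
\label{bad}
x\in Q,\qquad x\sigma(\beta_1\cdots\beta_j)\notin K_1\quad(0\le j\le m).
\end{equation}
For $u_1,\dots,u_m\in N$, put $y_0=x\kappa_0\bar u^{-1}$ and $y_j=y_{j-1}u_jt_j$. Then
$$x\sigma(\beta_1\cdots\beta_j)\kappa_j=x\kappa_0t_1\cdots t_j\in y_jN'.$$
Thus $f(y_j)>T$ for all $j$, and $y_0$ lies in the compact set $Q\,\Omega\,N'^{-1}$. The substitution $(x,u_1,\dots,u_m)\mapsto(y_0,u_1,\dots,u_m)$ preserves the measure. Applying~\eqref{contract} $m$ times and using $f\ge1$, we see that the set~\eqref{bad} has measure at most $C_Q\prod_jc(\beta_j)$.

The sum of these bounds over all words is at most $C_Q2^{-m}$. Hence, for almost every $x$, no $r$-track with $\gamma_0=1$ has $x\sigma(\gamma_j)\notin K_1$ for all $j\ge0$. The same holds for every $\gamma_0$, since $\pi$ is countable and preserves the measure.
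\end{proof}

An infinite component need not stay close to a geodesic ray, so one more argument is required.

\begin{proof}[Proof of Proposition~\ref{finite}]
There is a small $\delta>0$, depending only on $D$, with the following property. If a point $q$ is within distance $D$ of a ray $[p,\theta)$ and is far from $p$, then the directions from $q$ to $p$ and to $\theta$ make an angle at least $4\delta$. Choose $L$ so large that any broken geodesic ray with segments longer than $L$ and turning angles less than $\delta/2$ is proper and stays in the cone of half-angle $\delta/2$ about its first segment. This is possible because the perpendicular bisectors of its segments then bound nested half-planes.

Apply Lemma~\ref{descent} to finitely many short arcs covering the circle. For each resulting $\theta$, choose $\beta$ with $\beta o\in O_\theta$ very close to $\theta$. Let $E$ be the finite set of these elements. Now take $\sigma$ near $\rho$, and choose a new $\tau$ with $\tau R(\sigma(\beta))\le1$ for $\beta\in E$. By Lemma~\ref{height}, for every $x$, every $\gamma$ and every direction at $\gamma o$, there is $\beta\in E$ such that
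$$f(x\sigma(\gamma\beta))\le f(x\sigma(\gamma)),$$
and the segment $[\gamma o,\gamma\beta o]$ is longer than $L$ and makes an angle less than $\delta/2$ with that direction. By iteration, every cone of half-angle $\delta$ with apex $\gamma o$ contains a proper broken ray from the apex, along whose vertices $f$ does not increase.

Let $T=\max_{K_1}f$ and $l=2\max_{\beta\in E\cup F}\dist(o,\beta o)$. Let $K$ be a compact set containing $\{f\le T\}\sigma(\beta)$ for all $\sigma$ near $\rho$ and all $\beta$ with $\dist(o,\beta o)\le l$.

Take $x$ as in Lemma~\ref{rays}, and suppose that the component of $\gamma_0$ is infinite. Draw it in $\HH^2$ with geodesic edges, and let $\theta$ be an accumulation point at infinity. Choose $\gamma o$ far from $\gamma_0o$ and within distance $D$ of $[\gamma_0o,\theta)$, with $x\sigma(\gamma)\in K_1$. The directions from $\gamma o$ to $\gamma_0o$ and to $\theta$ bound two angles, each at least $4\delta$. Construct broken rays as above in the cones about their bisectors. Their union separates $\gamma_0o$ from a neighbourhood of $\theta$, so it meets an edge of the component. An endpoint of this edge is within distance $l$ of a point $\gamma'o$ with $f(x\sigma(\gamma'))\le T$. This contradicts the choice of $K$.
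\end{proof}

\section{A random perturbation and its states}
\label{states}

We keep $\rho$ Hitchin and Zariski dense, and start the proof that it is approximable. By Remark~\ref{formal}, we may replace $S$ by a finite cover.

\subsection{A cell decomposition}

Consider a cell decomposition of $S$ with one vertex and one face. The vertices of the universal cover are the elements of $\pi$. The half-edges at the vertex correspond to the generators and their inverses, and the half-edge $\beta$ leads from $\gamma$ to $\gamma\beta$. If $a$ is an edge, its two ends divide the other half-edges into two {\em fans}.

\begin{lemma}
\label{cells}
After passing to a finite cover, one can choose such a decomposition, an edge $a$, a parameter $\tau$, and in each fan several {\em blocks} $(\beta_0,\beta_1,\beta_2,\beta_3)$ of consecutive half-edges, so that:
\begin{itemize}
\item[(i)] all half-edges in all blocks belong to different edges;
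\item[(ii)] two further edges $c,d$ occur in the boundary word of the face only through one subword $[c,d]$;
\item[(iii)] for every $x\in X$, each fan contains a block such that
$$f(x\rho(\beta_i))\le\max\{1,f(x)/4\}\qquad(i=0,1,2,3).$$
\end{itemize}
\end{lemma}

\begin{proof}
Label four points of $\partial\HH^2$ by $a,b,a^{-1},b^{-1}$ in cyclic order. Apply Lemma~\ref{descent} to the arcs $(a,b)$ and $(a^{-1},b^{-1})$. Close to each resulting $\theta$, label eight consecutive points by new symbols
$$p,\ q,\ p^{-1},\ q^{-1},\ p',\ q',\ p'^{-1},\ q'^{-1}.$$
The pairs of fixed points of elements of $\pi$ are dense among all pairs. Taking high powers, we can therefore assign an element $g\in\pi$ to each symbol so that $g^{\pm1}o$ is as close as we like to the point labelled $g^{\pm1}$. The half-planes of points closer to $g^{\pm1}o$ than to $o$ then have disjoint closures. So these elements freely generate a Schottky group $H$, and the segments $[o,go]$ project to an embedded rose in $H\backslash\HH^2$ with the prescribed cyclic order. By Scott's theorem~\cite{Sc}, this rose embeds in a finite cover of $S$.

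A regular neighbourhood of the rose has one boundary component. This is true for the order $a,b,a^{-1},b^{-1}$, and inserting $p,q,p^{-1},q^{-1}$ at a corner does not change the number of components. The rose is $\pi_1$-injective, so its complement is not a disc and has positive genus. Cut the complement into a disc by a standard system of loops based at the corner between $b^{-1}$ and $a$. One of the new handles gives $c,d$.

The blocks are the quadruples $(p^{-1},q^{-1},p',q')$. Choose $\tau$ with $\tau R(\rho(\beta))\le\frac14$ for all their elements $\beta$. Then (iii) follows from Lemmas~\ref{height} and~\ref{descent}.
\end{proof}

From now on $S$ denotes this cover. Apply Proposition~\ref{finite} to it, with two vertices joined when they lie on a common face. Enlarging $K$, we may assume that $K=\{f\le T\}$ with $T\ge4$. Fix a symmetric neighbourhood $V$ of $1$, so small that no element of $V^2\setminus\{1\}$ fixes a point of $K$. Our aim is a $V$-approximation of $\rho$.

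\subsection{The random representation}

The common centralizer of $\rho(c)$ and $\rho(d)$ in the Lie algebra of $G$ is zero. Indeed, an element of it is diagonal in the eigenbasis of $\rho(c)$ and preserves the attracting line of $\rho(d)$. By (H1) this line lies in no coordinate hyperplane, so the element is scalar. It follows that the commutator map $G^2\to G$ is a submersion at $(\rho(c),\rho(d))$; see~\cite{Go}. Hence any small change of $\rho$ on the other edges extends, continuously, to a representation close to $\rho$.

Let $B\subset V$ be a small open ball about $1$. Split it into two sets $B_{\rm in}$ and $B_{\rm out}$ of equal Haar measure, with the closure of $B_{\rm in}$ contained in $B$. For each block, choose $(g_1,g_2)$ uniformly at random from
$$(B_{\rm in}\times B_{\rm out})\cup(B_{\rm out}\times B_{\rm in}).$$
Thus {\em each of $g_1,g_2$ is uniform in $B$, and one of them always lies in $B_{\rm in}$}. Put
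$$\sigma(\beta_1)=\rho(\beta_1)g_1,\qquad\sigma(\beta_2)=\rho(\beta_2)g_2.$$
Let $\sigma=\rho$ on the remaining edges other than $c,d$, and solve the relation for $\sigma(c),\sigma(d)$. This defines a random representation $\sigma$.

Let $B_0$ be a much smaller symmetric neighbourhood of $1$. Partition $K$ into finitely many Borel sets $C$, called {\em boxes}, each with a point $x_C\in C$ such that $C\subset x_CB_0$. Choosing first $B$ and then $B_0$ small enough, we ensure the following.

\begin{itemize}
\item[(B1)] We always have $\sigma\in\U$, and $B_0\sigma(\beta)B_0\subset\rho(\beta)V$ for all generators $\beta$.
\item[(B2)] For every box $C$, each fan contains a block such that $x\rho(\beta_i)$ and $x\sigma(\beta_i)$ lie in $K$ for all $x\in C$, all $\sigma$ and all $i$.
\item[(B3)] $\rho(\beta)^{-1}B_0^2\,\rho(\beta)\,B_{\rm in}\,B_0^2\subset B$ for every $\beta$ in a block.
\end{itemize}
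For (B2), use Lemma~\ref{cells}(iii) at $x_C$.

\subsection{States}

Let $x\in X$ be Haar distributed and independent of $\sigma$. The distribution of $z=(x,\sigma)$ is invariant under the action $(x,\sigma)\gamma=(x\sigma(\gamma),\sigma)$ of $\pi$.

Given $z$, label each vertex $\gamma$ of the universal cover by the box containing $x\sigma(\gamma)$, or by $\infty$ if $x\sigma(\gamma)\notin K$. The {\em pattern} of a vertex, edge or face consists of its type (its image in $S$) and the list of labels of its vertices. A pattern is {\em low} if it does not contain $\infty$. There are finitely many patterns $q$. Let $\Prob(q)$ be the probability that a given cell of the relevant type has pattern $q$.

By Proposition~\ref{finite}, the vertices labelled $\infty$ almost surely form finite components. The {\em patch} of a component is the set of all cells having a vertex in it. Every cell with a non-low pattern lies in exactly one patch.

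As in~\cite{Bo}, finitely many patches suffice to reproduce these probabilities. For a non-low pattern $q$, let $n_q(z)$ be the number of cells with pattern $q$ in the patch of the component of $1$, divided by the number of vertices of this component. Put $n_q(z)=0$ if $x\in K$. Let each cell with pattern $q$ share a unit mass equally among the vertices of its component. By invariance, the expectation of $n_q$ is $\Prob(q)$. The mean of a bounded random vector in a finite-dimensional space is a convex combination of finitely many of its values, which may be taken on any set of full measure. So there are finitely many finite patches, coming from points $z_i=(x_i,\sigma_i)$, and positive weights on them, such that the weighted number of their cells with pattern $q$ equals $\Prob(q)$ for every non-low $q$.

\begin{definition}
A {\em state} $s$, with {\em weight} $w(s)$, is one of the following:
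\begin{itemize}
\item[-] a low pattern of positive probability, weighted by this probability;
\item[-] a cell of one of the chosen patches, with the weight of this patch.
\end{itemize}
\end{definition}

A state of a face or an edge restricts to a state of each of its sides and vertices. The restriction is the corresponding cell of the same patch if its pattern is not low, and is the pattern otherwise. The construction gives two properties.

\begin{itemize}
\item[(S1)] The total weight of the states with pattern $q$ is $\Prob(q)$.
\item[(S2)] Each restriction map pushes weights forward to weights.
\end{itemize}
Indeed, (S2) at a low state follows from (S1). At a cell of a patch it holds because the patch contains all cells of which this one is a side or a vertex.

\subsection{Loss of memory along the cut}

Cut $S$ along $a$. We get a surface $Y$ with two boundary circles, both oriented as $a$. The face has $k\ge6$ sides different from $a$, which we number cyclically. The part of its boundary between the sides $i$ and $i+1$ is {\em passage $i$}. It is either a corner or a side labelled $a$.

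Walk along a boundary circle, just inside $Y$. We go through a periodic sequence of passages, crossing one half-edge of the fan between each two. One period is a {\em turn}, and it contains one side labelled $a$. Every passage occurs exactly once in a turn of exactly one of the two circles.

If a face state $s$ restricts to the edge state $e$ on side $i$, put
$$P_i(s'\mid s)=\frac{w(s')}{w(e)}$$
for face states $s'$ restricting to $e$ on the paired side, and $P_i(s'\mid s)=0$ otherwise. By (S2), these transition probabilities define a bi-infinite Markov chain of face states along each boundary circle, in which every face state has distribution $w$. The probability of seeing $s$ at passage $i$, with neighbours $s_i$ and $s_{i+1}$ across the sides $i$ and $i+1$, is
\begin{equation}
\label{triple}
Q_i(s_i,s,s_{i+1})=w(s)\,P_i(s_i\mid s)\,P_{i+1}(s_{i+1}\mid s).
\end{equation}
Each chain determines a sequence of states of the edge $a$, one for each turn.

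\begin{prop}
\label{memory}
The two boundary circles give the same distribution of sequences of states of $a$.
\end{prop}

\begin{proof}
All states met in the fan between two successive sides $a$ restrict to the same state $v$ of the central vertex. We show that, given $v$, the next state $e$ of $a$ is independent of all the previous ones. Its conditional probability is then $w(e)/w(v)$ if $e$ starts at $v$, and zero otherwise. This rule is the same for both circles, which proves the proposition.

If $v$ is a vertex of a patch, it determines $e$, and there is nothing to prove. Let $v$ be a box $C$, and condition on it throughout. Take the block given by (B2). The states of its four edges are low, so they are described by the boxes $C_0,\dots,C_3$ at their far ends. These form a Markov chain, and it suffices to prove that $C_0$ and $C_3$ are independent.

Each pair $(C_i,C_{i+1})$ is read off the pattern of one face. By (S1), it is therefore distributed as the pair of boxes containing $x\sigma(\beta_i)$ and $x\sigma(\beta_{i+1})$, where $x$ is uniform in $C$.

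For $i=1,2$, call $C_i$ {\em inner} if $C_i\subset x\rho(\beta_i)B$ for every $x\in C$. If $C_1$ is inner, the probability that $x\sigma(\beta_1)\in C_1$ does not depend on $x\in C$. This is because $g_1$ is uniform in $B$ and $g\mapsto x\rho(\beta_1)g$ is injective on $B$. On the other hand, $x\sigma(\beta_0)=x\rho(\beta_0)$ depends on $x$ alone. Hence, for a fixed value of $C_0$, the function
$$u(C_1)=\Prob(C_0\mid C_1)-\Prob(C_0)$$
vanishes on inner boxes. In the same way, $u'(C_2)=\Prob(C_3\mid C_2)-\Prob(C_3)$ vanishes on inner boxes. Both functions have mean zero.

One of $g_1,g_2$ always lies in $B_{\rm in}$, so by (B3) one of $C_1,C_2$ is always inner. Thus $u(C_1)u'(C_2)=0$, and
\begin{align*}
\Prob(C_0,C_3)&=\mathbb E\bigl[(\Prob(C_0)+u(C_1))(\Prob(C_3)+u'(C_2))\bigr]\\
&=\Prob(C_0)\Prob(C_3).\qedhere
\end{align*}
\end{proof}

\section{Gluing the cover}
\label{gluing}

In this section we turn the weights into a finite cover. Solving gluing equations by an explicit product of weights is a standard device; compare~\cite{Bo} and the graphs with fins of~\cite{W}.

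\begin{prop}
\label{cover}
There is a finite cover of $S$ whose faces carry states, such that the two restrictions to each edge coincide.
\end{prop}

A {\em circuit} is a pair of cyclic sequences of face states, one along each boundary circle of $Y$, satisfying two conditions. Consecutive faces agree on their common edge, and the two sequences make the same number of turns and give the same states of $a$, turn by turn. An {\em occurrence} $\omega$ is a position in one of the two sequences of a circuit. It determines a passage $i$ and a triple $(s_i,s,s_{i+1})$.

\begin{lemma}
\label{circuits}
There are finitely many circuits with positive weights $\mu$ such that, for every passage $i$ and every triple,
\begin{equation}
\label{statistics}
\sum\mu(\omega)=Q_i(s_i,s,s_{i+1}).
\end{equation}
Here the sum is over the occurrences with this passage and triple, and $\mu(\omega)$ is the weight of the circuit containing $\omega$.
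\end{lemma}

\begin{proof}
By Proposition~\ref{memory}, we can couple the two chains as follows. First choose the common sequence of states of $a$, and then choose the two chains independently given this sequence. Regard the face states in one turn of both circles as a single letter. We obtain a stationary process on a finite alphabet. The distribution of two consecutive letters is a circulation on a finite directed graph, and hence a positive combination of directed cycles. These cycles are the circuits. Any three consecutive passages lie in two consecutive turns, which gives~\eqref{statistics}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
A {\em tile} is a list of occurrences $(\omega_1,\dots,\omega_k)$ such that, for some face states $s,s_1,\dots,s_k$, each $\omega_i$ has passage $i$ and triple $(s_i,s,s_{i+1})$. We think of it as a copy of the face with state $s$, and give it the weight
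\begin{equation}
\label{tile}
w(s)\prod_{i=1}^kP_i(s_i\mid s)\ \prod_{i=1}^k\frac{\mu(\omega_i)}{Q_i(s_i,s,s_{i+1})}.
\end{equation}
By~\eqref{triple} and~\eqref{statistics}, the tiles containing a given occurrence $\omega$ have total weight $\mu(\omega)$.

The {\em mark} of side $i$ of a tile is the pair $(\omega_{i-1},\omega_i)$. Replace each of these occurrences by its neighbour in its sequence across side $i$. This gives a mark for the paired side, with the roles of $s$ and $s_i$ exchanged. We call it the {\em opposite} mark.

To find the total weight of the tiles with a given mark, sum~\eqref{tile} over the other occurrences using~\eqref{statistics}, and then over the other $s_j$. The sides $i-1$, $i$, $i+1$ are distinct, so the result is
$$\frac{w(s)P_{i-1}P_iP_{i+1}\,\mu(\omega_{i-1})\mu(\omega_i)}{\bigl(w(s)P_{i-1}P_i\bigr)\bigl(w(s)P_iP_{i+1}\bigr)}
=\frac{\mu(\omega_{i-1})\,\mu(\omega_i)\,w(e)}{w(s)\,w(s_i)}.$$
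Here $P_j=P_j(s_j\mid s)$, and $e$ is the state of side $i$. This expression is symmetric in $s$ and $s_i$. Therefore the weights~\eqref{tile} satisfy the following conditions:
\begin{itemize}
\item[(a)] opposite marks have the same total weight;
\item[(b)] all occurrences of one circuit, in both of its sequences, have the same total weight.
\end{itemize}
These are homogeneous linear equations with integer coefficients, so they also have a solution in positive integers.

Take that many copies of each tile, and glue the sides with opposite marks in pairs. All vertices of $Y$ lie on its boundary, so no branching occurs and we obtain a finite cover $Y'\to Y$, possibly disconnected. Every boundary circle of $Y'$ runs through one sequence of one circuit a whole number of times.

Let $l_1,l_2,\dots$ be the numbers of turns of these circles, and let $l$ be a large common multiple. Cap the circles by discs with cone points of orders $l/l_j$. The resulting orbifolds are hyperbolic, so they have finite covers by surfaces. Remove the discs and take suitable numbers of copies. This gives a cover $Y''\to Y'$ of constant degree in which every boundary circle makes exactly $l$ turns.

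By (b), the two sequences of each circuit are followed by equally many boundary circles of $Y''$. Glue these circles in pairs, matching corresponding turns. The result is a finite cover of $S$, and the states also agree along the lifts of $a$.
\end{proof}

\begin{theorem}
\label{main}
For $n\ge3$, every Hitchin representation $\pi\to SL_n(\R)$ is approximable.
\end{theorem}

\begin{proof}
By (H3) and Remark~\ref{formal}, we may assume that $\rho$ is Zariski dense and use the construction above. Let $\pi'$ be the fundamental group of a component of the cover in Proposition~\ref{cover}.

Attach a point of $X$ to each vertex state. To a box $C$ attach $x_C$, and to a vertex $\gamma$ of the patch coming from $z_i$ attach $x_i\sigma_i(\gamma)$.

Each face state is realized by a face of the universal cover and some $z=(x,\sigma)$, where $z=z_i$ if the state belongs to the $i$-th patch. For a vertex $\gamma$ of this face, let $h_\gamma\in B_0$ move $x\sigma(\gamma)$ to the point attached to its state. This element is unique if $x\sigma(\gamma)\in K$, and we take $h_\gamma=1$ otherwise. To the side from $\gamma$ to $\gamma\beta$ assign
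$$g=h_\gamma^{-1}\sigma(\beta)h_{\gamma\beta}.$$
By (B1), $g\in\rho(\beta)V$. It takes the point attached to the initial vertex to the point attached to the terminal one, and the product of these elements around the face is $1$.

The element $g$ depends only on the state of the edge. For an edge of a patch this is clear. For a low state, two possible values differ by an element of $V^2$ fixing a point of $K$, so they coincide.

Lifting to the universal cover, we get $\pi'$-invariant elements $g(\gamma,\beta)$ on the edges, with trivial product around every face. Choose $\varphi(1)\in G$ representing the point attached to the vertex $1$, and define $\varphi$ by $\varphi(\gamma\beta)=\varphi(\gamma)g(\gamma,\beta)$. Then $\Gamma\varphi(\gamma)$ is the point attached to $\gamma$. For $\gamma'\in\pi'$ it follows that $\rho'(\gamma')=\varphi(\gamma')\varphi(1)^{-1}$ lies in $\Gamma$. Invariance of $g$ gives $\varphi(\gamma'\gamma)=\rho'(\gamma')\varphi(\gamma)$. So $(\pi',\rho',\varphi)$ is a $V$-approximation of $\rho$.
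\end{proof}

\begin{proof}[Proof of the Main Theorem]
Only Zariski density remains to be arranged. Take $V$ from Proposition~\ref{stable}. By (H3), choose a Zariski dense Hitchin representation $\rho_1$ so close to $\rho$ that all sufficiently good approximations of $\rho_1$ are $V$-approximations of $\rho$. Choose $\gamma$ with $\alpha_1(\rho_1(\gamma))\ne\alpha_{n-1}(\rho_1(\gamma))$. By Proposition~\ref{stable} applied to $\rho_1$, a sufficiently good approximation $\rho'$ has $\alpha_1\ne\alpha_{n-1}$ on a power of $\gamma$ lying in $\pi'$. Thus $\rho'$ is Zariski dense by (H3).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{entropy} and~\ref{convex}]
Entropy is continuous on the Hitchin component and equals $2/(n-1)$ at Fuchsian points~\cite{PS}. It takes arbitrarily small values~\cite{Z}, and hence all values in $(0,2/(n-1)]$. It is unchanged by finite covers, and~\eqref{lengths} changes it by a factor within $e^{\pm\varepsilon}$. This proves Corollary~\ref{entropy}.

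For $n=3$, Hitchin representations are exactly the holonomies of convex projective structures~\cite{CG}, and $\xi^1$ parametrizes the boundary of the invariant domain. So Corollary~\ref{convex} follows from the convergence of the flag curves.
\end{proof}

\section{Friezes on bordered surfaces}
\label{bordered}

Let $M$ be a compact oriented surface with $\chi(M)<0$ and non-empty boundary. Suppose that every boundary component has marked points and that there are no punctures.

A {\em decorated flag} $A$ is a sequence of non-zero vectors $A^k=u_1\wedge\dots\wedge u_k$, $0<k<n$, where $u_i\in\R^n$. By a {\em positive real $SL_n$-frieze} on $M$ we mean a positive point of the space $\mathcal A_{SL_n,M}$ of~\cite{FG}. Up to signs, which play no role below, it consists of a holonomy $\rho:\pi_1(M)\to G$ and an equivariant positive family of decorated flags at the lifts of the marked points. Its {\em entries} are the numbers
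$$|A^i\wedge B^j\wedge C^k|,\qquad i+j+k=n,\quad 0\le i,j,k<n,$$
where $A,B,C$ are the flags at the vertices of a triangle of any triangulation. Positivity is an open condition that can be checked on the triangles and quadrilaterals of one triangulation.

The frieze is {\em integral} if all entries are integers. For $n=2$ the entries are the $\lambda$-lengths. Unlike~\cite{FT}, we do not require the entries on boundary arcs to equal $1$, so these are friezes with coefficients.

\begin{theorem}
\label{friezes}
Let $F$ be a positive real $SL_n$-frieze on $M$ with $n\ge3$, let $\Delta$ be a triangulation, and let $\varepsilon>0$. There are a finite cover $M'\to M$, a positive integral frieze $F'$ on $M'$ with holonomy in $SL_n(\Z)$, and an integer $m>0$, such that on the lift of $\Delta$ every entry of $F'$ is within a factor $e^{\pm\varepsilon}$ of $m$ times the corresponding entry of $F$.
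\end{theorem}

\begin{proof}
The holonomy $\rho$ is a positive representation with loxodromic boundary holonomy~\cite{FG}. It therefore extends, up to signs, to a Hitchin representation of the double of $M$; see~\cite[Section~9]{LM}. Take a $V$-approximation of this extension and restrict it to $\pi_1(M)$. Let $M'$ correspond to $\pi'\cap\pi_1(M)$.

The group $\pi_1(M)$ acts freely on the lifts of the marked points. For orbit representatives $p$, put $A'(\gamma p)=\varphi(\gamma)A(p)$. This family is $\rho'$-equivariant. For small $V$, its restriction to any triangle or quadrilateral of the lift of $\Delta$ is uniformly close, modulo $G$, to that of the original family. Hence it is positive and has almost the same entries there.

There are finitely many marked points on $M'$, so a further small equivariant perturbation makes all flags rational. Now multiply all vectors $u_i$ by a common denominator $m_0$ of those at the orbit representatives. As $\rho'$ is integral, every entry becomes the absolute value of the determinant of an integer matrix. All entries have been multiplied by $m=m_0^n$.
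\end{proof}

\begin{remark}
Theorem~\ref{main} is false for $n=2$, since $SL_2(\Z)$ is virtually free. In that case the series in (H4) diverges. For a cocompact lattice in $SL_2(\R)$, however, one can take $K=X$ and omit Section~\ref{cusp}. The remaining argument then recovers the theorem of Kahn and Markovi\'c~\cite{KM2}.
\end{remark}

\begin{remark}
The proof gives no explicit bound on the degree of the cover. It also does not treat friezes on punctured surfaces. There the circuits around the punctures would need unipotent holonomy, and Lemma~\ref{circuits} does not provide this.
\end{remark}

\end{document}
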